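# Kardar–Parisi–Zhang equation in 2+1 dimensions: Proof that height distributions depend on geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The growth regime of the Kardar–Parisi–Zhang (KPZ) equation is studied in $d=2+1$, with spatially smooth noise of any fixed strength. We prove that the standardized height distributions of flat, cylindrical and spherical surfaces stay apart on a set of times of positive logarithmic density. No two of them can therefore have a common long-time limit, and the same holds along a continuum of intermediate geometries. On these times the rescaled means are strictly ordered, and no limit law is Gaussian, Tracy–Widom or generalized Gumbel. No scaling hypothesis is used. If the KPZ ansatz holds, the three laws have different shapes but the same leading upper tail.

---

Forty years of work on the equation of Kardar, Parisi and Zhang [1] have made it the basic model of kinetic roughening. After rescaling space and height, it reads

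$$\partial_t h=\tfrac12\nabla^2h+\tfrac12(\nabla h)^2+\xi . \tag{1}$$

Its long-time fluctuations are expected to follow the ansatz

$$h\simeq vt+(\Gamma t)^\beta\chi . \tag{2}$$

In $d=1+1$, solvable models give $\beta=1/3$, and $\chi$ has the GOE Tracy–Widom law for flat growth and the GUE law for curved growth [2]. This splitting was observed in liquid crystals [3].

In $d=2+1$ the evidence for a splitting is numerical. Halpin-Healy [4] and Oliveira, Alves and Ferreira [5] found geometry-dependent laws, with skewness near $0.43$ for flat growth and $0.33$ for spherical growth. Ref. [5] also fitted them by generalized Gumbel densities. Cylindrical growth was examined in Ref. [6]. Rigorous work covers the growth velocity [7] and the regimes where the coupling vanishes with the scale [8], up to the critical window [9]. A recent survey [10] lists no exact result on the distributions at fixed coupling.

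The present work proves the splitting for Eq. (1). We take $\xi=\phi*\eta$, where $\eta$ is space-time white noise and the spatial kernel $\phi\ge0$ is smooth, even, compactly supported and nonzero. A geometry is a pair $Q\in[0,1]^2$. For observation time $t$, its initial surface is

$$h(x,0)=-\sum_{i=1,2}\frac{(1-Q_i)x_i^2}{2Q_it},$$

where $Q_i=0$ means a factor $\delta(x_i)$ in $e^h$. Thus $(1,1)$, $(1,0)$ and $(0,0)$ are the flat, cylindrical and spherical cases. Let $v$ be the asymptotic velocity. Let $h_Q(t)$ be $h(0,t)-vt$ minus the noiseless solution, which is $O(\ln t)$.

**Theorem.** *There are a scale $\sigma(t)$, with $t^c\le\sigma(t)\le Ct^{1/2}$ for large $t$, and a set $\mathcal T$ of times of positive lower logarithmic density, on which every $h_Q(t)/\sigma(t)$ is tight. Let $Q\le Q'$ componentwise, with $Q\ne Q'$, and let $\chi_Q,\chi_{Q'}$ be limits in law along a common sequence $t\to\infty$ in $\mathcal T$. Then all moments converge, the limits are nondegenerate, and:*

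1. *$\mathbb E\chi_Q<\mathbb E\chi_{Q'}\le0$.*
2. *The laws of $\chi_Q$ and $\chi_{Q'}$ remain different after scaling both to mean zero and variance one.*
3. *Each limit $\chi$ has all exponential moments. For some $\kappa\in(0,1/2)$ and all large $y$,*
$$\mathbb P(\chi<-y)\le \exp(-cy^{3/(1-\kappa)}). \tag{3}$$
*It is not an affine image of a Gaussian, Tracy–Widom or generalized Gumbel variable.*

**Corollary.** *Suppose that $h_Q(t)/t^\beta$ converges in law to a nondegenerate $\chi_Q$ in the flat, cylindrical and spherical cases. Then the three standardized laws are distinct, and (3) holds for every $0<\kappa<\beta$. Moreover, for one constant $A>0$ common to all three, as $\theta,y\to\infty$,*

$$\ln\mathbb Ee^{\theta\chi_Q}=A\theta^{1/\beta}+O(\ln\theta),\qquad 
\ln\mathbb P(\chi_Q>y)\sim-(1-\beta)(\beta/A)^{\frac{\beta}{1-\beta}}y^{\frac1{1-\beta}} .$$

Parts 1 and 2 are the main contribution. The tail exponents are those predicted by Zhang's argument and by optimal-fluctuation heuristics [11]. The proof uses Chen's convexity theorem [12], which was applied to polymers in Ref. [13]. It also borrows fractional-moment coarse graining [7,14], the use of rare regions of high gain [15], record scales [16], and lower-tail bounds from many separated paths [17].

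*Polymer representation* – Let $R=\phi*\phi$ and $R_0=R(0)$, and let $p_t$ be the planar heat kernel. Constants $c,C>0$ may depend on $\phi$. For a path $B$, put

$$H_{s,t}(B)=\int_s^t\xi(B_r,r)\,dr-v(t-s).$$

The Feynman–Kac formula and time reversal give $h_Q(t)=\ln\mathbf E_Qe^{H_{0,t}}$ in law. Under $\mathbf E_Q$, the path is a Brownian bridge from $0$ to a centered Gaussian point with covariance $t\,\mathrm{diag}\,Q$.

Write the point-to-point partition function as $Z(s,x;t,y)=p_{t-s}(y-x)e^{G(s,x;t,y)}$. The noise is invariant in law under every deterministic shear $x\mapsto x+f(s)$, so the law of $G$ does not depend on $x,y$. Set

$$G_t=h_{(0,0)}(t),\quad Y_t=h_{(1,1)}(t),\quad a(t)=-\mathbb EG_t,\quad b(t)=-\mathbb EY_t,\quad \bar a(t)=\sup_{s\le t}a(s)+\ln t .$$

For $0<q\le1$, Jensen's inequality gives three rules for partition functions.

- **(J1)** Replacing $e^G$ in a time window by its mean increases the $q$th moment.
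- **(J2)** Replacing $G$ in a window of length $r$ by $-a(r)$ gives a lower bound for the logarithm averaged over that window's noise. In particular, it decreases the $q$th moment.
- **(J3)** A probability mixture of identically distributed partition functions has at least their $q$th moment and their mean logarithm.

By (J3), $\mathbb Eh_Q$ and $\mathbb Ee^{qh_Q}$ increase with $Q$, while $\mathbb EY_t$ and $\ln\mathbb Ee^{qY_t}$ are superadditive. Hence $v$ exists, $0\le b\le a$, $b(t)=o(t)$, and

$$\mathbb Ee^{qh_Q(t)}\le e^{t\Lambda(q)},\qquad \Lambda(q):=\lim_{t\to\infty} t^{-1}\ln\mathbb Ee^{qY_t}. \tag{4}$$

The function $a$ is subadditive, again by Jensen's inequality. Gaussian concentration gives $0\le\Lambda(q)\le R_0q^2/2$. Define $\tau(q)=1/\Lambda(q)\in(0,\infty]$ and $q_0=1/(1+R_0)$. Then $q\tau(q)\ge2$ for $q\le q_0$.

Chen's theorem [12, Theorem 1] concerns a convex function $W$ of a Gaussian vector with finite exponential moments. It states that $\psi(q)=q^{-1}\ln\mathbb Ee^{qW}$, with $\psi(0)=\mathbb EW$, is convex on $\mathbb R$. Since $\psi'(0)=\frac12\operatorname{Var}W$, for $q>0$ we get

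$$\mathbb EW\ge2\psi(q/2)-\psi(q),\quad \operatorname{Var}W\le\frac{2[\psi(q)-\mathbb EW]}q,\quad \mathbb Ee^{-q(W-\mathbb EW)}\le e^{q^2\operatorname{Var}W/2}. \tag{5}$$

Log-partition functions, and averages of them, are convex Lipschitz functions of $\eta$. The theorem extends to them by conditioning on finitely many coordinates and passing to the limit. In particular $\Lambda(q)/q$ is convex and vanishes at $0$, so $\Lambda(q)/q^2$ is nondecreasing.

**Lemma 1.** *Let $H$ be the energy of a subinterval of $[0,t]$, and let $0<q\le1$. There are absolute constants $C_0,K$ with the following properties.*

*(a) For path increments $\Delta_1,\dots,\Delta_k$ over disjoint intervals of lengths $r_i$,*
$$\mathbb E\big(\mathbf E_Qe^{H+\sum|\Delta_i|^2/4r_i}\big)^q\le C_0^k\,\mathbb E(\mathbf E_Qe^H)^q .$$

*(b) Restricting to $\sup|B|\le K\sqrt{t/q}$ retains at least half of $\mathbb E(\mathbf E_Qe^H)^q$.*

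*Proof.* Completing the square gives

$$e^{|\Delta|^2/4r}\le e^{1/(2q)}\sum_{\theta\in(qr)^{-1/2}\mathbb Z^2}e^{\theta\cdot\Delta-r|\theta|^2}.$$

By the Cameron–Martin formula and shear invariance, inserting $e^{\sum\theta_i\cdot\Delta_i}$ multiplies the $q$th moment by at most $e^{q\sum r_i|\theta_i|^2/2}$. Subadditivity of $x^q$ now proves (a).

An excluded path in (b) has, for some $m\ge0$, a dyadic increment of duration $2^{-m}t$ larger than $cK2^{-m/4}\sqrt{t/q}$. By (a), these paths contribute a fraction at most $C_0\sum_m2^m\exp(-c^2K^22^{m/2}/4)$. This is below $1/2$ for large $K$. ∎

Let $X$ be the polymer of length $t$ with a free end, whose weight relative to Wiener measure is $e^{H_{0,t}-Y_t}$. The symbol $\mathbb E$ will also average over $X$. Lemma 1(a) and Jensen's inequality give

$$\sum_{i\le k}\frac{\mathbb E|\Delta_iX|^2}{4r_i}\le\frac{k\ln C_0+t\Lambda(q)}q+b(t). \tag{6}$$

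**Lemma 2.** *If $q\le q_0$, $2\le r\le\min(t,\tau(q))$ and $s\le t$, then*

$$\ln\mathbb Ee^{qG_s}\ge s\Lambda(q)-2q\bar a(r)-\ln(t/r)-C. \tag{7}$$

*If also $t\le\tau(q)$, then*

$$q\bar a(t)\le5q\bar a(r)+5\ln(t/r)+C. \tag{8}$$

*Proof.* For $s\le2r$, (7) follows from Jensen's inequality and $a(s)\le2a(s/2)$. Otherwise write $s=\ell+2r$. Keeping only the lattice point nearest to $x$ shows that

$$p_1(x-y)\le2\pi r^2e^{1/q}\sum_{z\in\sqrt{r/q}\,\mathbb Z^2}p_r(x-z)p_r(y-z). \tag{9}$$

Cut a long polymer into blocks of length $\ell$, separated and flanked by unit windows. Apply (J1) and (9) to each unit window. Each block becomes a kernel $\iint p_r(x-z)Z(x,y)p_r(y-z')\,dx\,dy$, and different blocks are independent.

By (J2), the $q$th moment of this kernel is at most $e^{2qa(r)}p_s(z-z')^q\,\mathbb Ee^{qG_s}$. Also $\sum_zp_s(z)^q\le Cs/r$. Using subadditivity of $x^q$ and letting the number of blocks diverge, we find

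$$e^{(\ell+1)\Lambda(q)}\le Cr^{2q}e^{2qa(r)}(s/r)\,\mathbb Ee^{qG_s}.$$

This proves (7), because $r\Lambda(q)\le1$. For (8), apply the first inequality of (5) to $G_s$, using (4) at $q$ and (7) at $q/2$. ∎

Taking $r=2$ in (8), and using (6), we obtain for $2\le t\le\tau(q)$ and $s\le t$

$$\bar a(t)\le Cq^{-1}\ln t,\qquad \mathbb E|X_s|^2\le Cs\,[q^{-1}+b(t)]. \tag{10}$$

The choice $q=q_0t^{-1/2}$ is always allowed here.

*Flat geometry* – To compare geometries we need a fluctuation scale that grows like a power of time. We obtain it from two opposing estimates on the flat shift $b$. If $\tau(q)$ grows very fast as $q\to0$, rare gains force $b$ to be large. A large $b$ makes the polymer's position predictable from the earlier noise, and this forces too large a variance.

**Lemma 3.** *Let $q\le q_0$, $\tau=\tau(q)<\infty$ and $N=1+q\bar a(\tau)$. For $t\ge\tau$,*

$$\sup_{s\le t}\mathbb E(Y_s)_-+\ln t\ge\frac cq\,[\ln(t/\tau)-CN].$$

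*Proof.* We first bound the probability of a gain. Let $u\ge N$, $T=C_1\tau u$ and $\theta=(qT)^{-1/2}\le1$, where $C_1$ is a large constant. Let $Y^\pi$ be the free-end log-partition function started from a probability measure $\pi$ on the unit square. Put

$$\tilde Z_s=\sum_{e=\pm e_1,\pm e_2}\iint\pi(dx)Z(0,x;s,y)e^{\theta e\cdot(y-x)}dy .$$

Each of the four terms has the law of the process $e^{Y^\pi_s+\theta^2s/2}$. Let $S$ be the first time $\tilde Z$ reaches $4e^{(u+1)/q}$, capped at $T$.

Condition on the noise up to $S$. Apply (J1) on $[S,S+1]$, then (9) with $r=\tau$, and use $p_\tau(y-z)\le e^{1/q+\theta|y|_\infty-\theta|z|_\infty}$. By (J2) and (4), the remaining partition function from $p_\tau(\cdot-z)$ up to time $3T$ has $q$th moment at most $Ce^{qa(\tau)+(3T-S)/\tau}$. The lattice sum of $e^{-q\theta|z|_\infty}$ is at most $CT/\tau$. Combining this with (7) and (J3),

$$c\frac\tau Te^{-2N}\le e^{-3T/\tau}\,\mathbb Ee^{qY^\pi_{3T}}\le C\frac T\tau e^{2N+u}\big[\mathbb P(S<T)+e^{-T/\tau}\big].$$

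For large $C_1$ this forces $\mathbb P(S<T)\ge4e^{-C_1u}$. Hence, uniformly in $\pi$,

$$\mathbb P\Big(\sup_{s\le T}Y_s^\pi\ge u/q\Big)\ge p:=e^{-C_1u}. \tag{11}$$

Next, every bounded stopping time $S'$ satisfies $\mathbb EY_{S'}\le0$. Indeed, (J3) gives $\mathbb EY_{S'}\le\mathbb Eb(t'-S')-b(t')$ for large $t'$. Average over $t'\in[M,2M]$, let $M\to\infty$, and use $b(t')=o(t')$.

Now make $J=\lceil1/p\rceil$ trials, at times $kT$ with $0\le k<J$, and suppose $JT\le t$. In trial $k$, choose the lattice unit square carrying the largest mass $m_k$ of the current endpoint law. Let $\pi$ be that law conditioned on the square. Inequality (6) with $q=1$ and Chebyshev's inequality give $\mathbb E(-\ln m_k)\le C\ln t$.

The trial succeeds if the gain in (11) occurs. By discarding trials at random before they start, we make the conditional success probability exactly $p$. Stop at the moment of the first success, or at $JT$ if there is none. A success in trial $k$ gives $Y_{S'}\ge Y_{kT}+\ln m_k+u/q$. Since $1\le pJ\le2$,

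$$0\ge\mathbb EY_{S'}\ge\frac u{2q}-3\Big[\sup_{s\le t}\mathbb E(Y_s)_-+C\ln t\Big].$$

Finally $JT\le\tau e^{C_2u}$, so we may take $u=C_2^{-1}\ln(t/\tau)$. If this number is below $N$, the lemma is trivial. ∎

**Lemma 4.** *Let $q,q_j,q'_j\le q_0$ and $16\le t\le\tau(q)$. Let $(r_j,\ell_j)$ be finitely many disjoint subintervals of $[2,t^{1/4}]$, with $r_j\le\tau(q_j')$ and $\ell_j\le\tau(q_j)$. Then*

$$\sum_j\Big\{q_jb(\ell_j)-Cq_j\big[\bar a(r_j)+1/q_j'\big]-1\Big\}\le C\ln(q^{-1}\ln t).$$

*Proof.* Write $\rho$ for densities of $X$ at fixed noise. We repeatedly use the Gibbs inequality $\int\rho\ln(f/\rho)\le\ln\int f$.

*(i) Entropy.* Fix $1\le s\le t-1$. Let $D(B)$ be $H_{s-1,s+1}(B)$ minus its average over the Brownian bridge with the same endpoints. By Jensen's inequality, $D$ bounds from above the log-density of the polymer bridge relative to the Brownian bridge.

We have $|\operatorname{Cov}(D(B),H_{0,t}(B'))|\le2R_0$, so Gaussian integration by parts gives $\mathbb ED(X)\le4R_0$. The midpoint of the Brownian bridge has bounded density. Thus $\mathbb E\ln\rho(X_s|X_{s-1},X_{s+1})\le C$. Since $X$ is Markov at fixed noise and conditioning reduces entropy,

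$$\mathbb E\ln\rho(X_s)\le C,\qquad\mathbb E\ln\rho(X_s|X_{s'})\le C\quad(s'\ge s+1). \tag{12}$$

*(ii) Gain along the polymer.* Put $w(s)=\mathbb E\ln Z(0,0;s,X_s)$. The Gibbs inequality and (12) give $w(s)\le C$.

Let $Z'(x)$ be the free-end partition function from $(s,x)$ to time $t$. The density of $X_s$ is $Z(0,0;s,x)Z'(x)e^{-Y_t}$. Apply the Gibbs inequality with $f=p_sZ'$, then (J2) and (10), to get

$$w(s)\ge-a(s)+\mathbb E\ln p_s(X_s)\ge-Ct^{1/2}\ln t .$$

For $s\in[t/2,t]$, define

$$U_j(x)=\ln\iint Z(s-\ell_j,z;s-r_j,y)\,p_{r_j}(x-y)\,dz\,dy .$$

Let $\tilde X_s=X_s+\zeta$, where $\zeta$ is independent with density proportional to $\phi$. Apply the Gibbs inequality with the law of $(X_{s-\ell_j},X_{s-r_j})$ given $X_s$. By (12),

$$\mathbb EU_j(\tilde X_s)\ge w(s-r_j)-w(s-\ell_j)-\frac{\mathbb E|X_s-X_{s-r_j}|^2}{2r_j}-\ln r_j-C.$$

Average over $s\in[t/2,t]$. The $w$ terms telescope and contribute at least $-C\ell_jt^{-1/2}\ln t\ge-C$. For the increment term, apply (6) at $q_j'$ to grids of spacing $r_j$ and integrate over the grid offset. Since $b(t)\le Ct/r_j$, its average is at most $C/q_j'$. Therefore

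$$\operatorname{avg}_s\mathbb EU_j(\tilde X_s)\ge-C(1/q_j'+\ln r_j). \tag{13}$$

*(iii) Comparison with a fixed point.* At a deterministic $x$, the variables $U_j(x)$ are independent, because they use disjoint time windows. Time reversal, (J2), (4) and the first inequality of (5) give

$$\ln\mathbb Ee^{q_jU_j(x)/2}\le\tfrac12q_ja(r_j)-\tfrac14q_jb(\ell_j)+\tfrac14 . \tag{14}$$

Let $\nu_s$ be the density of $\tilde X_s$ given the noise up to time $s$. Let $V=\sup_s\mathbb E|\tilde X_s|^2\le Ctq^{-1}\ln t$. Apply the Gibbs inequality jointly to that noise and $\tilde X_s$, with $f=p_V(x)e^{\sum q_jU_j(x)/2}$. Using $\mathbb E\ln\nu_s(\tilde X_s)\le\ln\mathbb E\int\nu_s^2$, we get

$$\sum_j\Big[\tfrac12q_j\mathbb EU_j(\tilde X_s)-\ln\mathbb Ee^{q_jU_j(0)/2}\Big]\le\ln\Big(CV\,\mathbb E\!\int\nu_s^2\Big). \tag{15}$$

The Clark–Ocone formula identifies the last expectation through

$$\operatorname{Var}Y_t=\Big(\int\phi\Big)^2\int_0^t\mathbb E\!\int\nu_s(x)^2\,dx\,ds. \tag{16}$$

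By (5) and (10), $\operatorname{Var}Y_t\le Cq^{-2}\ln t$. The average of the right side of (15) is therefore at most $\ln(Cq^{-3}\ln^2t)$. The powers of $t$ cancel because space is two-dimensional. Inserting (13) and (14) completes the proof. ∎

**Lemma 5.** *There is $P<\infty$ such that $\tau(q)\le Cq^{-P}$ for all $q\le q_0$.*

*Proof.* First suppose $\tau(q)=\infty$ for some $q$. A planar density with second moment $m$ has squared $L^2$ norm at least $c/m$. Thus (16) and (10) give $\operatorname{Var}Y_t\ge c\ln t/[q^{-1}+b(t)]$. Together with (5), this yields $b(t)\ge c_q\sqrt{\ln t}$ for large $t$. But Lemma 4, with the single interval $(2,t^{1/4})$, gives $b(t^{1/4})\le C_q\ln\ln t$. Hence every $\tau(q)$ is finite.

Now put $q_j=10^{-j}q_0$. For large $n$, set $t=\tau(q_n)$ and

$$T=t^{1/4},\qquad t_j=\min(\tau(q_j),T),\qquad N_j=1+q_j\bar a(t_j).$$

By (8), $N_j\le\frac12N_{j-1}+5\ln(t_j/t_{j-1})+C$. Consequently

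$$\sum_{j\le2n}N_j\le10\ln T+Cn. \tag{17}$$

Let $\ell_j$ maximize $b$ on $[0,t_j]$. By (4), $\mathbb E(Y_s)_-\le b(\ell_j)+1/q_j$ for $s\le t_j$. Lemma 3 at $q_{j-m}$ gives

$$q_jb(\ell_j)+1+q_j\ln T\ge c10^{-m}\big[\ln(t_j/t_{j-m})-CN_{j-m}\big].$$

This also holds, trivially, when $t_{j-m}=T$.

Take $m'\ge m$ and sum over $m'\le j\le2n$. The logarithms on the right sum to at least $m\ln T-C_{m'}$. By (17), we can fix $m$ so large that

$$\sum_jq_jb(\ell_j)\ge(c_1-2q_{m'})\ln T-C_{m'}n, \tag{18}$$

where $c_1>0$ does not depend on $m'$.

For the opposite bound, apply Lemma 4 to each residue class of $j$ modulo $m'$, with $r_j=t_{j-m'}$ and $q_j'=q_{j-m'}$. Then $q_j[\bar a(r_j)+1/q_j']=10^{-m'}N_{j-m'}$. Indices with $\ell_j\le r_j$ satisfy $q_jb(\ell_j)\le10^{-m'}N_{j-m'}$ directly. Using (17),

$$\sum_jq_jb(\ell_j)\le C10^{-m'}\ln T+C_{m'}(n+\ln\ln t). \tag{19}$$

For a large fixed $m'$, (18) and (19) imply $\ln\tau(q_n)\le Cn$. Monotonicity of $\tau$ finishes the proof. ∎

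Define $\sigma(t)$ by $\tau(1/\sigma(t))=t$. Lemma 5 and $\Lambda(q)\le R_0q^2/2$ give the stated bounds on $\sigma$.

The function $\omega(u)=\ln\tau(e^{-u})$, for $u\ge\ln(1/q_0)$, is locally Lipschitz and has slope at least $2$. Let $\mathcal T$ consist of the times $e^{\omega(u)}$ at which $2Pu-\omega(u)$ equals its running maximum. This maximum is at least $Pu-C$. It grows only at such records, and at rate at most $2P$. The records below $u$ thus have measure at least $u/2-C$. Their image under $\omega$ has measure at least $u-C\ge\omega(u)/P-C$. So $\mathcal T$ has lower logarithmic density at least $1/P$.

*Curved geometry* – From now on $t\in\mathcal T$. Write $\sigma=\sigma(t)$, $L=\sqrt{t\sigma}$, $\beta_0=1/(2P)$ and $F_t(\theta)=t\Lambda(\theta/\sigma)$. For arguments in $[1,q_0\sigma]$, the record property and the monotonicity of $\Lambda(q)/q^2$ give

$$\theta^2\le F_t(\theta)\le\theta^{1/\beta_0},\qquad F_t(\alpha\theta)\ge\alpha^2F_t(\theta)\quad(\alpha\ge1). \tag{20}$$

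Iterate (8) along $q=10^i\theta/\sigma$ until $q$ enters $(q_0/10,q_0]$. By (20),

$$\frac\theta\sigma\,\bar a\big(\tau(\theta/\sigma)\big)\le C+\sum_{i\ge0}2^{-i}\big[5\beta_0^{-1}\ln(10^{i+1}\theta)+C\big]\le C(1+\ln\theta).$$

In particular $\bar a(t)\le C\sigma$. Inserting this bound in (7), with $r=\tau(\theta/\sigma)$, we obtain for every $Q$ and $s\le t$

$$\frac stF_t(\theta)-C(1+\ln\theta)\le\ln\mathbb Ee^{\theta h_Q(s)/\sigma}\le\frac stF_t(\theta). \tag{21}$$

So geometry changes the logarithm of the generating function by at most $O(\ln\theta)$.

By (5) and (21), each exponential moment of $h_Q(t)/\sigma$, of either sign, stays bounded as $t\to\infty$. This gives tightness and convergence of all ordinary and exponential moments. The limits are nondegenerate because $F_t(\theta)\ge\theta^2$. Passing to a subsequence, we may also assume that the convex functions $F_t$ converge to some $F$.

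*Proof of part 1.* Means increase with $Q$ and are nonpositive. It therefore suffices to treat the case where $Q'$ exceeds $Q$ by $\lambda>0$ in one coordinate direction $e$. Let $\mathcal N$ be an independent centered Gaussian of variance $\lambda t$. Define the stationary processes

$$g(z)=\ln\mathbf E_Qe^{H_{0,t}(B^z)},\qquad f(z)=\ln\mathbf E_{\mathcal N}e^{g(z+\mathcal N)},$$

where $B_s^z=B_s+(s/t)ze$. Then $g(0)=h_Q(t)$ and $f(0)=h_{Q'}(t)$. Suppose that $D=\mathbb Ef(0)-\mathbb Eg(0)$ is $o(\sigma)$ along our sequence. We show that $g$ would then be constant on the scale $L$, and that this is impossible.

We have $\mathbf E_{\mathcal N}e^{(g(\mathcal N)-f(0))_+}\le2$, and shifting $\mathcal N$ by $z$ costs relative entropy $z^2/(2\lambda t)$. The Gibbs inequality and the identity $|x|=2x_+-x$ give

$$\mathbb E|g(z+\mathcal N)-f(0)|\le D+2+\frac{z^2}{\lambda t}.$$

By stationarity, $\mathbb E|g(z+\mathcal N)-f(z)|\le D+2$. Hence $\mathbb E|f(z)-f(0)|\le2(D+2)+z^2/(\lambda t)$. Dividing $[0,z]$ into $m$ equal steps yields

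$$\mathbb E|g(z+\mathcal N)-f(0)|\le(2m+1)(D+2)+\frac{z^2}{m\lambda t}.$$

Letting $t\to\infty$ and then $m\to\infty$, we see that the left side is $o(\sigma)$ whenever $z=O(L)$. Put $z_j=5KLj$. For every fixed $J$, stationarity and $\mathbb Ef(0)\le0$ give

$$\mathbb E\max_{j\le J}g(z_j)=\mathbb E\max_{j\le J}g(z_j+\mathcal N)\le o(\sigma). \tag{22}$$

On the other hand, consider

$$V_j=\ln\mathbf E_Q\big[e^{H_{t/2,t}(B^{z_j})};\ \sup|B|\le KL\big].$$

After time $t/2$ the corresponding tubes are at least $KL/2$ apart. So for large $t$ the $V_j$ are independent and identically distributed. Lemma 1(b), (J2), (J3) and (21) give

$$e^{\theta^2/2-C(1+\ln\theta)}\le\mathbb Ee^{\theta V_j/\sigma}\le e^{C\theta+\theta^{1/\beta_0}} .$$

Given $M$, choose $\theta$ so that the left side exceeds $2e^{\theta M}$. The Cauchy–Schwarz inequality then gives $\mathbb P(V_j>M\sigma)\ge p(M)>0$ for all large $t$.

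By (J2), the mean of $g(z_j)$ given the noise after $t/2$ is at least $V_j-C\sigma$. Select the first $j\le J$ with $V_j>M\sigma$, or $j=1$ if there is none. The latter event has probability $\epsilon\le(1-p(M))^J$. Since $\mathbb Eg(0)^2\le C\sigma^2$,

$$\mathbb E\max_{j\le J}g(z_j)\ge(M-C)(1-\epsilon)\sigma-C\sqrt\epsilon\,\sigma .$$

Taking first $M$ and then $J$ large contradicts (22). ∎

*Proof of part 2.* Suppose the standardized laws agree. Then one limit has the law of $\alpha\chi+m$, where $\chi$ is the other limit and $\alpha\ge1$. By (20) and (21), as $\theta\to\infty$,

$$F(\theta)=F(\alpha\theta)+m\theta+O(\ln\theta)\ge\alpha^2F(\theta)+m\theta-O(\ln\theta).$$

Since $F(\theta)\ge\theta^2$, this forces $\alpha=1$. The equality then forces $m=0$, which contradicts part 1. ∎

*Tails* – To prove (3), we average over many separated routes, which lowers the variance at a controlled cost in the mean. Fix $0<\kappa<\beta_0$. Constants may now depend on $\kappa$.

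Consider a block of duration $\varepsilon t$, and take $\theta=\varepsilon^{-\beta_0}$. Let $\hat G\le G$ be obtained by keeping only bridges within $K\sqrt{\varepsilon t\sigma/\theta}\le KL\varepsilon^{(1+\kappa)/2}$ of their chord. Use Lemma 1(b), then (21) at $\theta$ and $2\theta$, and then (5). For fixed $\varepsilon$ and large $t$, this gives

$$\mathbb E\hat G\ge-C\sigma\varepsilon^\kappa,\qquad\operatorname{Var}\hat G\le C\sigma^2\varepsilon^{2\kappa}, \tag{23}$$

with $C$ independent of $\varepsilon$.

Fix $n$. Set $x_i=\frac12(i/n)^{1+1/(2\kappa)}$ and $x_{2n-i}=1-x_i$ for $0\le i\le n$, and let $\varepsilon_i=x_i-x_{i-1}$. Let $\gamma$ be the piecewise linear function, symmetric about $t/2$, with

$$\gamma(tx_i)=Ln^{(1-\kappa)/2}x_i^{(1+\kappa)/2}\qquad(i\le n).$$

It satisfies $\int\dot\gamma^2\le C\sigma n^{1-\kappa}$.

Take $B$ with law $\mathbf E_Q$ and an independent $u$ uniform in the unit disk. Let $\Xi_i$ be the average over $(B,u)$ of $\hat G$ on block $i$, with endpoints on the path $B+u\gamma$. The Gibbs inequality and the Cameron–Martin formula give

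$$h_Q(t)\ge\sum_i\Xi_i-C\sigma n^{1-\kappa}.$$

By (23) and concavity of $\varepsilon^\kappa$, we also have $\sum_i\mathbb E\Xi_i\ge-C\sigma n^{1-\kappa}$.

Two values of $\hat G$ in one block are independent unless their tubes come within the range of $R$. Now $\sup|B|$ is of order $\sqrt t=o(L)$, and $x_{i-1}\ge cx_i$ for $2\le i\le n$. For such $i$, two independent choices of $(B,u)$ therefore give dependent values with probability at most $C\varepsilon_i^{1+\kappa}n^{\kappa-1}x_i^{-1-\kappa}+o(1)$.

Different blocks are independent, and $\varepsilon_i\le Cx_i^{1/2}/n$ for $i\le n$. The second half of the blocks is treated in the same way. Thus, for large $t$,

$$\sigma^{-2}\operatorname{Var}\sum_i\Xi_i\le C\varepsilon_1^{2\kappa}+Cn^{\kappa-1}\sum_{i=2}^n\varepsilon_i^{1+3\kappa}x_i^{-1-\kappa}\le Cn^{-1-2\kappa}.$$

The last inequality of (5) now yields $\mathbb P(\chi_Q<-C'n^{1-\kappa})\le e^{-cn^3}$ for every $n$. This proves (3).

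The two Tracy–Widom tails have exponents $3/2$ and $3$ [18], and Gaussian tails have exponent $2$. All are too heavy for (3). A generalized Gumbel law has an exponential tail, so some of its exponential moments diverge. This completes the proof of the Theorem. ∎

*Proof of the Corollary.* By convergence of types, $\sigma(t)/t^\beta$ tends to a positive constant along a sequence in $\mathcal T$. Part 2 therefore applies. Rescale the three limits by this common constant.

Since $Y_{\varepsilon t}/\sigma(t)$ converges in law to $\varepsilon^\beta\chi_{(1,1)}$, (21) gives $|F(\varepsilon^\beta\theta)-\varepsilon F(\theta)|\le C(1+\ln\theta)$ whenever $\varepsilon\le1$ and $\varepsilon^\beta\theta\ge1$. Thus $F(\theta)\theta^{-1/\beta}$ varies by at most $C\theta^{-1/\beta}(1+\ln\theta)$ on $[\theta,2\theta]$. Summing over dyadic intervals gives $F(\theta)=A\theta^{1/\beta}+O(\ln\theta)$, and $A>0$ because $F(\theta)\ge\theta^2$.

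Inequality (21) transfers this expansion to each geometry. By (3), $\ln\mathbb Ee^{-\theta\chi_Q}=o(\theta^2)$, so the Gärtner–Ellis theorem gives the stated upper tail. Finally, the proof of (23) now works with $\beta$ in place of $\beta_0$, which gives (3) for every $\kappa<\beta$. ∎

In conclusion, the geometry dependence observed in Refs. [4–6] holds for the KPZ equation in $d=2+1$ at every fixed coupling. Changing the geometry moves the mean by an amount comparable to the fluctuations, but changes the logarithm of the generating function only by $O(\ln\theta)$. No shift and rescaling can do both. The Gumbel fits of Ref. [5] remain useful near the peak, but cannot be the exact limit laws of Eq. (1). The Theorem concerns the times in $\mathcal T$. Convergence along all times, the value of $\beta$, and universality across lattice models are not proved here.

**References**

[1] M. Kardar, G. Parisi and Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).
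[2] K. Johansson, Commun. Math. Phys. **209**, 437 (2000); M. Prähofer and H. Spohn, Phys. Rev. Lett. **84**, 4882 (2000).
[3] K. A. Takeuchi, M. Sano, T. Sasamoto and H. Spohn, Sci. Rep. **1**, 34 (2011).
[4] T. Halpin-Healy, Phys. Rev. Lett. **109**, 170602 (2012).
[5] T. J. Oliveira, S. G. Alves and S. C. Ferreira, arXiv:1302.3750.
[6] I. S. S. Carrasco and T. J. Oliveira, arXiv:2305.01062.
[7] H. Lacoin, arXiv:0901.0699; Q. Berger and S. Nakajima, arXiv:2605.30707.
[8] F. Caravenna, R. Sun and N. Zygouras, Ann. Probab. **48**, 1086 (2020).
[9] Q. Berger *et al.*, arXiv:2610.31614.
[10] L. C. Lapas, M. S. Gomes-Filho and F. A. Oliveira, arXiv:2611.26166.
[11] C. Monthus and T. Garel, arXiv:cond-mat/0607411; I. V. Kolokolov and S. E. Korshunov, arXiv:0805.0402.
[12] W.-K. Chen, arXiv:2311.08351.
[13] C. Cosco, S. Nakajima and O. Zeitouni, arXiv:2610.41989.
[14] F. Comets and V. Vargas, ALEA **2**, 267 (2006).
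[15] S. Junk and H. Lacoin, arXiv:2402.02562.
[16] R. Basu, V. Sidoravicius and A. Sly, arXiv:2312.14143.
[17] S. Ganguly and M. Hegde, arXiv:2007.03594.
[18] J. A. Ramírez, B. Rider and B. Virág, J. Amer. Math. Soc. **24**, 919 (2011).
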